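\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\def\Cox{\hfill$\Box$\medskip}
\def\ee{\epsilon}
\def\dd{\delta}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\one{{\bf 1}}
\def\pf#1{\medskip\noindent{\sc #1}: }

\begin{document}

\begin{center}
{\Large\bf Sharp asymptotics for the probability that\\[1ex]
Brownian motion almost contains a line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf ABSTRACT:}

\noindent Let $\P_\ee$ be the probability that a planar Brownian motion passes within $\ee$ of every point of a unit segment by time 1, and let $L=|\log\ee|$. We prove that
$$-\log\P_\ee=\frac{L^4-14L^3\log L}{2\pi^2}+O(L^3).$$
Pemantle's bounds for this quantity were of orders $L^2/\log^2L$ and $L^4$. We also find the exact exponential rate for covering a fraction $\theta$ of a segment, uniformly over the whole large deviation range $1/L\ll\theta\le1$.

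\section{Introduction}

Identify the plane with $\C$, and let $B_t=X_t+iY_t$ be a Brownian motion, started at 0 unless a subscript indicates otherwise. The Wiener sausage $R_\ee$ is the closed $\ee$-neighborhood of $B[0,1]$. A point is {\em covered} once the path has come within $\ee$ of it. Throughout, $L=|\log\ee|$.

The typical time needed to cover a two-dimensional region is now well understood. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} found its leading term on the torus, and Belius and Kistler \cite{BK} found the second term. Tightness on the sphere is proved in \cite{BRZ} and a limit law on the torus in \cite{DRZ}. The probability of covering much too early is known less precisely. Its logarithm is determined up to a subpolynomial factor for the discrete torus \cite{CGPV}, and up to a constant factor for a disk covered by independent excursions \cite{CP}. For the analogous event that a Gaussian free field stays positive, both the first and second order terms are known \cite{BDG,FLW}.

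Covering a segment is a different problem, because the path may spend all of its time very close to the target. Pemantle \cite{Pe} studied
$$\P_\ee=\P[R_\ee\supseteq[0,1]]$$
in order to show that the Brownian range contains no line segment. He proved that
$$cL^2/\log^2L\le-\log\P_\ee\le CL^4 .$$
For the event that a fraction $\theta$ of the segment is covered, his corresponding bounds are $c\theta^2L^2/\log^2L$ and $CL^2\log^2((1-\theta)/3)$. We know of no later improvement of these estimates. Our main result shows that the exponent 4 is correct, and identifies both the constant and the next term.

\begin{thm}\label{th1}
As $\ee\to0$,
$$-\log\P_\ee=\frac{L^4-14L^3\log L}{2\pi^2}+O(L^3).$$
\end{thm}

The gap for partial covering can be closed as well.

\begin{thm}\label{th2}
Fix a segment of length $a>0$ anywhere in the plane, and let $\Xi$ be the length of its intersection with $R_\ee$. For $0<\theta\le1$ put $s=\min\{|\log(1-\theta)|,L\}$. Then, uniformly as $\theta L\to\infty$,
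$$-\log\P[\Xi\ge\theta a]=(1+o(1))\,\frac{a^2s^2L^2}{2\pi^2}.$$
\end{thm}

\noindent{\em Remarks:}

\noindent 1. The constants have a simple explanation. Accumulating local time $u$ on the axis has probability about $e^{-u^2/2}$, and leaves a given point uncovered with probability about $e^{-\pi u/L}$. This accounts for the leading terms. At an extra cost $e^{-O(L^3)}$, the local time can be evened out down to scale $L^{-3}$. There remain $n=L-3\log L$ scales, and these require $\pi u=(n-\frac12\log n)^2$. Thus $14=4(3+\frac12)$. The term $\frac12\log n$ is the analogue of the correction in \cite{BK}, and a similar loss of scales occurs for the free field on a tree \cite{FHL}.

\noindent 2. Replacing $\ee$ by $2\ee$ changes $L^4$ by order $L^3$. Theorem~\ref{th1} therefore contains every term that is insensitive to the shape of the sausage. We do not identify the term of order $L^3$. In Theorem~\ref{th2}, the condition $\theta L\to\infty$ excludes only the range in which the probability stays bounded away from zero.

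\medskip
Both theorems rest on an estimate for the time $T_b$ at which $[0,b]$ is first covered. Below, $c$ and $C$ are positive constants that may change from line to line, and $\ee$ is sufficiently small. Put
$$u(m)=\pi^{-1}\big(L-\log m-\tfrac32\log L\big)^2 .$$

\begin{pr}\label{main}
If $1\le m\le L^3$ and $b\ge1/m$, then
\begin{equation}\label{upper}
\E e^{-m^2T_b/2}\le\exp\big(-bm(u(m)-CL)\big).
\end{equation}
If $L^2/4\le m\le L^2$ and $L^{-1/2}/2\le b\le1$, then
\begin{equation}\label{lower}
\E e^{-m^2T_b/2}\ge\exp\big(-bm(u(m)+CL)\big).
\end{equation}
\end{pr}

We end this section by deducing Theorem~\ref{th1}. Section 2 shows that among many disjoint disks, some are very likely to contain points that are covered late. Sections 3 and 4 prove (\ref{upper}) and (\ref{lower}). Section 5 derives Theorem~\ref{th2} by a repetition argument. Four routine lemmas are proved in the appendix.

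\pf{Proof of Theorem~\ref{th1} from Proposition~\ref{main}}
Let $u=u(L^2)$. We must show that $-\log\P_\ee=u^2/2+O(L^3)$. Note that $u(m)=u+O(L)$ for $L^2/4\le m\le L^2$. One direction follows from $\P_\ee\le e^{m^2/2}\E e^{-m^2T_1/2}$ with $m=u$.

For the other, let $N=\lceil\sqrt L\rceil$ and $b=1/N$. The proposition gives
$$\phi(m):=\E e^{-m^2T_b/2}=\exp(-bmu+O(bL^3)).$$
For $m\in[0.9u,1.1u]$, tilt the law of $T_b$ by $e^{-m^2T_b/2}/\phi(m)$. Evaluating $\phi$ at $m\sqrt{1\pm b}$ shows that the tilted means of $\exp(\pm\frac12bm^2(T_b-bu/m))$ are at most $e^{CbL^3}$. So for some constant $C_0\ge1$, the interval $|t-bu/m|\le C_0b^2$ has tilted probability at least $1/2$. Some subinterval of length $L^{-4}$ has tilted probability at least $cL^{-4}$, and its right endpoint $t$ satisfies
\begin{equation}\label{onet}
\P[T_b\le t]\ge cL^{-4}\phi(m)e^{m^2t/2}\ge\exp\Big(-\frac{b^2u^2}{2t}-CbL^3\Big).
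\end{equation}
Taking $u/m=1+C_0b$ and $u/m=1-2C_0b$ gives two such times,
$$t_+\in[b,\,b+2C_0b^2],\qquad t_-\in[b-3C_0b^2,\,b-C_0b^2].$$
Choose $t_1,\dots,t_N\in\{t_-,t_+\}$ with sum in $[1-6C_0b^2,1-b^2]$. Then
$$\sum b^2/t_i=\sum(2b-t_i+O(b^3))=1+O(1/L).$$

Now treat the intervals $[(i-1)b,ib]$ in turn. First spend time $b^3$ getting within $\ee$ of the left endpoint, which has probability at least $e^{-CL}$. Then cover, within time $t_i$, the translate of $[0,b]$ that starts at the current position, and stop as soon as this is done. By (\ref{onet}) and the strong Markov property, $\P_{2\ee}\ge\exp(-u^2/2-CL^3)$. Halving $\ee$ changes $u^2$ by $O(L^3)$. \Cox

\section{Local times of circles and a decoupling lemma}

The measures $\nu$ used below have densities with respect to area, or to length on circles and lines. Let $A^\nu_t$ be the continuous additive functional associated with $\nu$, normalized so that $A^\nu_t=\int_0^t\rho(B_s)ds$ when $\nu$ has area density $\rho$. If $\frac12\Delta f=\nu$, then It\^o's formula reads $df(B_t)=\nabla f\cdot dB_t+dA^\nu_t$.

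Let $D$ be an open disk not containing $B_0$, and let $z\in D$. Let $\varphi$ map $D$ conformally onto the unit disk with $\varphi(z)=0$. Put $g=g_z=-\log|\varphi|$ on $D$ and $g=0$ elsewhere. Let $\omega_z^s$ be harmonic measure from $z$ on the circle $\partial\{g>s\}$, and set
$$\Lambda^s_t=2\pi A_t^{\omega_z^s}.$$
For $0\le\alpha<\beta$,
\begin{equation}\label{radial}
(g(B_t)\vee\alpha)\wedge\beta=\alpha+\int_0^t\one_{\alpha<g<\beta}\nabla g\cdot dB+\tfrac12\Lambda^\alpha_t-\tfrac12\Lambda^\beta_t .
\end{equation}
Run on the clock of its martingale part, this is a Brownian motion reflected in $[\alpha,\beta]$, with occupation densities $\Lambda^s$. Call it the {\em radial motion} in the annulus $\{\alpha<g<\beta\}$. We use two classical facts.

\begin{description}
\item[(RK)] Let $\sigma$ be the first time that $\Lambda^k$ exceeds $x^2$. The {\em $(k,x)$-profile} $Z_t=(\Lambda^{k-t}_\sigma)^{1/2}$, $0\le t\le k$, is a Bessel process of dimension 2 started at $x$. The process $(\Lambda_\sigma^{k+t})^{1/2}$, $t\ge0$, is a Bessel process of dimension 0 started at $x$. This combines the two Ray--Knight theorems \cite[Ch.~XI, \S2]{RY}. When $x=0$, $\sigma$ is the hitting time of level $k$. See \cite{Je} for this use of circle local times.

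\item[(K)] Radial motions in disjoint annuli are independent, even when the annuli have different centers. Indeed, the martingales in (\ref{radial}) are orthogonal. By Knight's theorem \cite[Ch.~V, \S1]{RY} their time changes are independent Brownian motions, and these determine the reflected motions.
\end{description}

Both facts, with the same laws, remain true if $B$ is given a bounded adapted drift that vanishes in the disks concerned and after some fixed time. Call such a law {\em admissible}.

For a large integer $n$, write
\begin{equation}\label{vd}
v=\sqrt2\Big(1-\frac{\log n}{2n}\Big),\qquad d_j=1+\min\{j,n-j\}.
\end{equation}
The following barrier estimates, of the kind introduced by Bramson \cite{Br}, are proved in the appendix.

\begin{lem}\label{barrier}
Let $Z$ be a Bessel process of dimension 2, and let $Z_j^*=\max_{[j-1,j]}Z$.

$(i)$ Let $Z_0=x\ge0$, let $1\le k\le n$ be an integer, and let $q\ge1+|y|$. The probability that
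$$Z_k^*\ge x+vk+y\quad\mbox{and}\quad Z_j^*\ge x+vj-q-\min\{j,k-j\}^{1/3}\quad(1\le j<k)$$
is at most $Cq^3e^{-k-vy}$.

$(ii)$ Let $Z_0=0$ and $W_j=Z_j-vj$. There are constants $c_1,C_1$ such that, with probability at least $ce^{-n}$,
\begin{equation}\label{late}
W_n\le2,\qquad W_j\ge c_1d_j^{1/3},\qquad|W_j-W_{j-1}|\le C_1d_j^{1/4}\qquad(j=1,\dots,n).
\end{equation}
\end{lem}

Let $D$ be centered on the real axis, with radius at least $2e^n\ee$. Use coordinates in which $D$ is the unit disk. Call $z\in e^{3-n}\Z\cap[0,1/4]$ {\em late} if its $(n,0)$-profile satisfies (\ref{late}). Call $D$ {\em hard} (with parameter $n$) if it contains a late point. Since $\varphi(x)=(x-z)/(1-zx)$,
\begin{equation}\label{mob}
\tfrac34e^{-g_z(x)}\le|x-z|\le\tfrac54e^{-g_z(x)}\qquad(x\in D).
\end{equation}
Hence $z$ is not covered before $g_z(B)$ reaches $n$. If $z$ is late and is covered by time $t$, it follows that
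\begin{equation}\label{need}
A_t^{\omega_z^0}\ge(vn)^2/2\pi=\pi^{-1}(n-\tfrac12\log n)^2 .
\end{equation}

\begin{lem}\label{hard}
There is a constant $c_2>0$ with the following property. For any $l$ disjoint disks as above, each with its own sufficiently large parameter, and under any admissible law, the probability that none is hard is at most $e^{-c_2l}$.
\end{lem}

The proof is a multiscale second moment argument in the manner of \cite{DPRZ,BK,BRZ}. We arrange it so that it involves only events determined by disjoint annuli. Then (K) gives exact factorization, both within a disk and between disks.

\pf{Proof}
First consider one disk, and let $N$ be the number of its late points. By Lemma~\ref{barrier}$(ii)$, $\E N\ge c$. Take two grid points with $e^{-k-1}<|z-w|\le e^{-k}$, so that $1\le k\le n-3$. Put $j=n-k-2$ and $d=d_k$. By (\ref{mob}), the annuli
$$\{0<g_z<k-1\},\qquad\{k+2<g_z<n\},\qquad\{k+2<g_w<n\}$$
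are disjoint.

Let $E_z(y)$ be the event that the $(n,0)$-profile of $z$ has $W_1,\dots,W_j\ge0$ and $W_j\ge y$, and define $E_w(y)$ likewise. These events are determined by the radial motions in the second and third annuli. For $i\ge1$ let $x=v(j+3)+i$, and let $F_z(i)$ be the event that the $(k-1,x)$-profile of $z$ is at least $x+vt-i$ at $t=1,\dots,k-1$. This is determined by the first annulus. Lemma~\ref{barrier}$(i)$ gives
$$\P[E_z(y)]\le C(1+|y|)^3e^{-j-vy},\qquad\P[F_z(i)]\le Ci^3e^{-k+vi}.$$

Suppose $z$ is late, and let $i=\lceil W_{j+3}\rceil$. Summing the increments in (\ref{late}) from the nearer end gives $1\le i\le Cd^2$. When level $n$ is first hit, $\Lambda^{k-1}\le x^2$. Local times only increase afterwards, so $F_z(i)$ holds. Consequently
\begin{equation}\label{pair}
\one_{z,w\ {\rm late}}\le\sum_{1\le i\le Cd^2}\one_{F_z(i)}\,\one_{E_z(i-Cd^{1/4})}\,\one_{E_w(cd^{1/3})}.
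\end{equation}
By (K), the right side has mean at most $Cd^C\exp(-k-2j+Cd^{1/4}-cd^{1/3})$. There are at most $Ce^{k+2j}$ pairs with this value of $k$. Let $N'$ be $N$ plus the sum of the right sides of (\ref{pair}) over all ordered pairs. Then $N^2\le N'$. Since Lemma~\ref{barrier}$(i)$ also gives $\E N\le C$, we have $\E N'\le C$.

For any real $a$,
$$\one_{N=0}\le(1-aN)^2\le1-2aN+a^2N'.$$
For a small constant $a>0$, the right side has mean at most some $e^{-c_2}<1$. Multiply these inequalities over the $l$ disks and expand. Each term is a constant times a product of indicators determined by disjoint annuli. By (K), the mean of the product is therefore the product of the means. \Cox

\section{Proof of the upper bound}

We prove (\ref{upper}). Write $T=T_b$ and $u=u(m)$. Let $\Gamma$ be a large constant, to be chosen at the end. Only constants written $C_\Gamma$ depend on it. Put $K=\lceil\Gamma bmL\rceil$ and $r=b/K$, so that
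\begin{equation}\label{mrl}
1/(2\Gamma)\le mrL\le1/\Gamma .
\end{equation}
For $i\in\Z$ and $j\ge1$, let $D_{ij}$ be the open disk whose diameter is the interval
$$r\cdot[\,i+\tfrac14+2^{-j-1},\ i+\tfrac14+2^{-j}\,].$$
These disks are disjoint. Let $\omega_{ij0}$ be the uniform probability measure on $\partial D_{ij}$. For $k\ge1$, let $\omega_{ijk}$ have density $1+\cos k\vartheta$ with respect to it, where $\vartheta$ is the angle.

Suppose integers $j_i\ge1$ and $k_i\ge0$ are given for $0\le i<K$, and put $j_i=1$, $k_i=0$ for all other $i$. Let $\omega_i=\omega_{ij_ik_i}$, and let $x_i$ be its barycenter, which is real. Define
\begin{equation}\label{nu}
w_i=\frac{x_{i+1}-x_{i-1}}2,\qquad\nu=\sum_{i\in\Z}w_i\omega_i,\qquad h(x)=\frac1\pi\int K_0(m|x-y|)\,d\nu(y),
\end{equation}
where $K_0$ is the modified Bessel function. Thus $\frac12\Delta h=\frac12m^2h-\nu$. The weights lie in $[3r/4,5r/4]$. They are those of the trapezoid rule, which makes $h$ very close to the potential of Lebesgue measure on the axis.

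\begin{lem}\label{pot}
There is a constant $C_2$ such that
$$1/m-C_2r\le h(x)\le1/m+C_2rj_i$$
whenever $|{\rm Im}\,x|\le r$ and $ir\le{\rm Re}\,x\le(i+1)r$. Moreover $\nabla h/h$ is bounded.
\end{lem}

The proof is in the appendix.

\pf{Proof of (\ref{upper})}
We first find circles on which a covering path must have large local time. Let $J=\lfloor L/2\rfloor$. For $j\le J$, give $D_{ij}$ the parameter $n_j=\lfloor\log(r2^{-j-3}/\ee)\rfloor$, which lies in $[L/2,L]$. For $0\le i<K$, let $j_i$ be the least $j\le J$ for which $D_{ij}$ is hard, or $J+1$ if there is none. We claim that for some $k_i\ge0$,
\begin{equation}\label{G}
A_T^{\omega_i}\ge u-L(j_i+C_\Gamma)+\Gamma Lk_i .
\end{equation}
If $j_i=J+1$, the right side is negative for $k_i=0$. Otherwise, (\ref{need}) and (\ref{mrl}) give a point $z\in[0,1/4]$, in the coordinates of $D_{ij_i}$, with $A_T^{\omega_z^0}\ge u-L(j_i+C_\Gamma)$. The Poisson kernel is $1+2\sum_{k\ge1}z^k\cos k\vartheta$. So $\omega_z^0$ is a convex combination of the measures $\omega_{ij_ik}$, with weight $2z^k$ on each $k\ge1$. The mean of $k$ under these weights is less than 1. Hence some $k$ satisfies $A_T^{\omega_{ij_ik}}-\Gamma Lk\ge A_T^{\omega_z^0}-\Gamma L$, which proves the claim.

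Now fix deterministic sequences $j_i\le J+1$ and $k_i$. Let $G$ be the event that (\ref{G}) holds for all $0\le i<K$. Let $H$ be the event that no $D_{ij}$ with $j<j_i$ is hard. We bound $\E[e^{-m^2T/2};G\cap H]$ and then sum over the sequences.

Let $h$ be as in (\ref{nu}), let $h_0=1/m-C_2r$, and define the $C^1$ function
$$\Phi(x)=\log x\quad(x<h_0),\qquad\Phi(x)=\tfrac12\log\big(h_0(2x-h_0)\big)\quad(x\ge h_0).$$
Then $x\Phi'(x)\le1$. Also $\Phi''=-(\Phi')^2$ below $h_0$, and $\Phi''=-2(\Phi')^2$ above it. Split the martingale part of $\Phi(h(B))$ as $M+M'$, where $M$ is accumulated on $\{h<h_0\}$ and $M'$ on $\{h\ge h_0\}$. Since $|Y_T|\le\ee\le r$, Lemma~\ref{pot} gives $h(B_T)\ge h_0$. With $i=-1$ it gives $h(0)\le1/m+C_2r$. Hence $\Phi(h(B_T))-\Phi(h(0))\ge-1$, and It\^o's formula yields
\begin{equation}\label{ito}
-\tfrac12m^2T\le1-\int_0^T\Phi'(h(B_t))\,dA^\nu_t+M_T-\tfrac12\langle M\rangle_T+M'_T-\langle M'\rangle_T .
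\end{equation}

On the support of $\omega_i$ we have $\Phi'(h)\ge m/(1+3C_2mrj_i)$. This lower bound lies in $[m/2,m]$ when $\Gamma$ is large. Use (\ref{mrl}), together with $u\le L^2$, $bm\ge1$ and $\sum_{0\le i<K}w_i\ge b-r$. We find that on $G$ the integral in (\ref{ito}) is at least
$$S:=bmu-C_\Gamma bmL+\sum_{0\le i<K}\Big(\frac{k_i}6-\frac{Cj_i}\Gamma\Big).$$

Write ${\cal E}(M)=\exp(M-\frac12\langle M\rangle)$. The martingale terms in (\ref{ito}) are the logarithm of ${\cal E}(M){\cal E}(2M')^{1/2}$. As $M$ and $M'$ are orthogonal, Cauchy--Schwarz gives
$$\E[e^{-m^2T/2};G\cap H,\,T\le t]\le e^{1-S}\,\E[{\cal E}(M+2M')_{T\wedge t}]^{1/2}\,\E[{\cal E}(M)_{T\wedge t};H]^{1/2}.$$
The first expectation on the right is at most 1. The density ${\cal E}(M)_{T\wedge t}$ defines an admissible law, because its drift is bounded and vanishes in the strip $|{\rm Im}\,x|\le r$. By Lemma~\ref{hard}, the second expectation is at most $\exp(-c_2\sum(j_i-1))$.

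Let $t\to\infty$, and choose $\Gamma$ so that $C/\Gamma\le c_2/4$ in the definition of $S$. The sum over all sequences is then at most $C^K\exp(-bmu+C_\Gamma bmL)$. Since $K\le2\Gamma bmL$, this proves (\ref{upper}). \Cox

\section{Proof of the lower bound}

We cut a tilted Brownian path into independent pieces. A Poisson collection of such pieces covers the segment with a probability that can be bounded below by the FKG inequality. We then show that it costs little to string the collection into a single path.

Dilate space by $L^3$. Put $\mu=mL^{-3}$, $K=\lceil bL^3\rceil$ and $n=\lceil L-3\log L\rceil$. Then $\mu$ is of order $1/L$ and $K\ge L^{5/2}/2$. With $v$ as in (\ref{vd}), $u:=u(m)=(vn)^2/2\pi+O(L)$. In this section, covering refers to radius $e^{-n}$, and $T$ is the time needed to cover $[0,K]$. It suffices to show that $\E e^{-\mu^2T/2}\ge e^{-\mu uK-CK}$.

Let $\Sigma$ be the strip $|{\rm Im}\,x|\le5$. Under $\Q$, give $Y$ a drift of size $\mu$ toward the axis whenever $B\notin\Sigma$. Let $\ell$ be the average of the local times of $Y$ at $5$ and $-5$, and let
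$$V_t=\mu\ell_t+\tfrac12\mu^2\int_0^t\one_\Sigma(B_s)\,ds .$$
By the formulas of Tanaka and Girsanov, $\E e^{-\mu^2T/2}=\Q[e^{-V_T}]$. So it is enough to prove that
\begin{equation}\label{goal}
\Q[V_T\le\mu uK+CK]\ge e^{-CK}.
\end{equation}

We introduce regenerations by Nummelin's splitting \cite{Nu}. For $j\in\Z$, let $U_j$ and $H_j$ be the open disks of radii $1/2$ and $1/4$ about the point $(j,4)$. The time-one density $p^{U_j}(x,x')$ of Brownian motion killed on leaving $U_j$ is at least a constant $\dd_0$ on $H_j\times H_j$. Suppose a step $B[k,k+1]$, with $k$ an integer, stays in $U_j$ and has both ends in $H_j$. Then give it the {\em mark} $j$ with probability $\dd_0/p^{U_j}(B_k,B_{k+1})$.

After a step marked $j$, the position is uniform on $H_j$ and independent of the past. The successive marks therefore form a Markov chain, with transition matrix $p(i,j)$, say. A {\em piece} is the path from the end of one marked step to the end of the next, and its {\em type} is this pair of marks. Given the marks, the pieces are independent. Let $\Q^i$ be the law of a piece with initial mark $i$, and let $\zeta$ be its duration. For $\nu$ carried by $\Sigma$, put $\gamma(\nu)=\sup_x\Q_x[A_3^\nu]$.

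The estimate (\ref{goal}) follows from the next three lemmas.

\begin{lem}\label{pieces}
The following hold with constants independent of $\mu$.

$(i)$ $p(i,j)=p(j,i)=p(0,j-i)$ and $p(0,1)\ge c$. The joint law of $V_\zeta$ and the part of the range in $|{\rm Im}\,x|\le3$ is the same for types $(i,j)$ and $(j,i)$.

$(ii)$ For a constant $\kappa$, and every $\nu$ carried by $\Sigma$, $\kappa\sum_i\Q^i[A^\nu_\zeta]=\nu(\C)$.

$(iii)$ For such $\nu$ and every integer $l\ge1$, $\Q^i[(A_\zeta^\nu)^l]\le l!\,(C\gamma(\nu))^{l-1}\Q^i[A_\zeta^\nu]$.

$(iv)$ At any stopping time at which a piece is in $\Sigma$, its remaining duration has conditional mean at most $C/\mu$.
\end{lem}

Define $u'$ by $2\pi u'=(vn+2y)^2$, where $y$ is a constant, and put $w=\kappa u'$. Let ${\cal P}$ be a Poisson process of pieces with intensity $w\sum_i\Q^i$.

\begin{lem}\label{local}
The constant $y$ can be chosen so that, for all large $n$, ${\cal P}$ covers $[0,1]$ with probability at least $3/4$.
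\end{lem}

Let $J$ be an interval of $M$ integers, and let ${\cal P}_J$ consist of the pieces of ${\cal P}$ with both marks in $J$. Their types, with orientation forgotten, are the edges of a random multigraph on $J$, possibly with loops. Denote its law by $\Pi$. For a multigraph $G$ on $J$ with $|G|$ edges, let ${\cal C}(G)$ be the following event for the chain started at $\min J$: its first $|G|+M-1$ steps use exactly the edges of $G$ together with those of the nearest neighbor path through $J$.

\begin{lem}\label{euler}
If all degrees of $G$ are even, then ${\cal C}(G)$ has probability at least
$$p(0,1)^{M-1}\exp\Big(-w\sum_{i\in J,\,j\notin J}p(i,j)\Big)\,\Pi(G).$$
\end{lem}

\pf{Proof of (\ref{goal})}
Take $J=\{-d,\dots,K+d\}$ with $d=\lceil C_3L^{3/2}\rceil$, so that $M\le2K$. Consider a unit interval $[j,j+1]\subseteq[0,K]$. A piece that comes within distance 1 of it then spends mean time at least $c$ within distance 2. By Lemma~\ref{pieces}$(ii)$, the expected number of such pieces in ${\cal P}$ is at most $CL^2$. By $(iv)$ and Chebyshev's inequality for $X$, a proportion at most $C/(\mu d^2)$ of them have final mark outside $J$. By $(i)$, the same holds for the initial mark. For large $C_3$ the expected number of these exceptional pieces is at most $1/4$. So ${\cal P}_J$ covers $[j,j+1]$ with probability at least $1/2$.

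Increasing events of a Poisson process are positively correlated \cite[Theorem 20.4]{LP}. Hence ${\cal P}_J$ covers $[0,K]$ with probability at least $2^{-K}$.

By $(ii)$ and translation invariance, $\kappa\Q^0[V_\zeta]=\mu+5\mu^2$. The measure defining $V$ has $\gamma\le C\mu$. So by $(iii)$ and the exponential formula for Poisson sums, the total $V({\cal P}_J)$ over all pieces satisfies
$$\log\E e^{V({\cal P}_J)}\le u'M(\mu+C\mu^2)\le\mu uK+CK .$$
Also, ${\cal P}_J$ has more than $2wM$ pieces with probability at most $e^{-cwM}$. Thus with probability at least $2^{-K-1}$, the collection ${\cal P}_J$ covers $[0,K]$, has at most $2wM$ pieces, and has $V({\cal P}_J)\le\mu uK+CK$. Let $q(G)$ be the conditional probability of this event given that the multigraph is $G$.

Suppose $|G|\le2wM$. There is a unique set of nearest neighbor edges whose addition to $G$ gives a multigraph $G'$ with even degrees. Adding an edge $e$ of multiplicity $G_e$ multiplies $\Pi$ by $2wp(0,1)/(G_e+1)$. Since $1/x\ge e^{-x}$, we get $\Pi(G')\ge e^{-CM}\Pi(G)$. By $(iv)$,
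$$w\sum_{i\in J,\,j\notin J}p(i,j)\le w\sum_j|j|\,p(0,j)\le CL^{5/2}\le CK.$$
So Lemma~\ref{euler} shows that ${\cal C}(G')$ has probability at least $e^{-CK}\Pi(G)$.

Start the diffusion uniformly on $H_{-d}$. Let ${\cal A}$ be the event $V_T\le\mu uK+C'K$, with $C'$ large. Condition on a sequence of marks realizing ${\cal C}(G')$, and select the first $G_e$ pieces of each unoriented type $e$. By $(i)$, the selected pieces cover $[0,K]$ with total $V$ at most $\mu uK+CK$ with probability $q(G)$. The other pieces are independent of these, number at most $2M$, and have nearest neighbor types. Their total $V$ is therefore at most $K$ with probability at least $1/2$. Hence
$$\Q[{\cal A}\cap{\cal C}(G')]\ge e^{-CK}\Pi(G)q(G).$$
A sequence of marks and the number $|G'|$ determine $G'$, and each $G'$ arises from at most $2^M$ multigraphs $G$. So each outcome is counted at most $3wM2^M$ times when we sum over $G$. This gives $\Q[{\cal A}]\ge e^{-CK}$.

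Finally, start from the origin. With probability at least $e^{-Cd}$, the path stays in the interior of $\Sigma$ for $d+1$ steps and the last of these is marked $-d$. This adds at most $d$ to $V$, and (\ref{goal}) follows. \Cox

Lemma~\ref{pieces} is proved in the appendix. We now prove the other two.

\pf{Proof of Lemma~\ref{local}}
In this proof, additive functionals are summed over all pieces of ${\cal P}$. For $z\in[0,1]$, let $\Lambda^s(z)$ be the local time of Section 2 for the unit disk about $z$. For $0\le k\le n$, let $F_k(z)$ be $2\pi$ times the time spent in the annulus $e^{-k-1}<|x-z|<e^{-k}$, divided by its area. This is a weighted average of $\Lambda^s(z)$ over $s\in[k,k+1]$, and its mean is $2\pi u'$. It suffices to show that $F_n>0$ on $[0,1]$ with probability at least $3/4$.

We begin with continuity in $z$. Let $\nu$ be a signed measure on $\Sigma$ with $|\nu|(\C)\le C$ and $\gamma(|\nu|)\le C(k+1)$. Since $u'\le n^2$, Lemma~\ref{pieces} and the exponential formula give
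\begin{equation}\label{conc}
\E\exp\frac{|A^\nu-u'\nu(\C)|}{(k+1)n}\le C .
\end{equation}
The derivative $F_k'(z)$ is $e^kA^\nu$ for such a measure $\nu$ of total mass zero. Indeed, $\nu$ has bounded density with respect to the uniform probability measures on the two boundary circles. Integrate $|F_k'|$ and use Jensen's inequality. On an interval of length at most $\eta e^{-k}$, the oscillation of $F_k$ then exceeds $xn$ with probability at most $C\exp(-x/(\eta(k+1)))$.

Let $\eta_k=(y+d_k)^{-4}$. For each $k\ge1$, divide $[0,1]$ into $\lceil e^k/\eta_k\rceil$ equal intervals. The preceding bounds show that, with probability tending to 1 as $y\to\infty$ uniformly in large $n$, both of the following hold:
\begin{itemize}
\item $F_0\ge(vn+y)^2$ on $[0,1]$;
\item for $1\le k\le n/2$, $F_k$ oscillates by at most $n$ on each of its intervals.
\end{itemize}
Assume that they do. Put $\beta_0=vn+y$ and
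$$\beta_k=v(n-k)-d_k^{1/3}+2\qquad(1\le k\le n),$$
so that $1+(n-k)\le\beta_k\le1+2(n-k)$ for $k\ge1$.

If $F_n$ vanishes somewhere, there is a least $k\ge1$ such that $F_k(z^*)<\beta_k^2$ for some $z^*$. Let $z$ be the left endpoint of the interval containing $z^*$. Then
\begin{equation}\label{cross}
\min_{s\in[k,k+1]}\Lambda^s(z)\le(\beta_k+1)^2,\qquad\max_{s\in[l,l+1]}\Lambda^s(z)\ge\beta_l^2\quad(0\le l<k).
\end{equation}
The second assertion follows from the minimality of $k$. For $k\le n/2$, the first follows from the oscillation bound. For $k>n/2$, the annulus about $z^*$ contains an annulus about $z$ with a fraction $1-C\eta_k$ of its area. The minimum is then at most $(1+C\eta_k)\beta_k^2\le\beta_k^2+1$.

Fix $k$ and $z$. We bound the probability of (\ref{cross}). The pieces that meet the unit disk about $z$ may be taken to be an initial segment of an infinite i.i.d.\ sequence. From its first visit on, each is a Brownian motion while in the disk, and it stops outside the disk. Concatenating the sequence gives one reflected radial motion, to which (RK) and (K) apply. The quantities $\Lambda^s(z)$ are its local times at some random time.

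Let $x_i=\beta_k+1+i$. Let $I$ be the least $i\ge1$ such that, when the local time at level $k$ first exceeds $x_i^2$, the local times at all levels in $[k,k+1]$ exceed $(\beta_k+1)^2$. By (K), $I$ is independent of all the $(k,x_i)$-profiles. A Bessel process of dimension 0 has bounded drift above 1, so (RK) gives $\P[I=i]\le Ce^{-ci^2}$.

Local times increase with time. So on the event (\ref{cross}) with $I=i$, the $(k,x_i)$-profile satisfies $Z_j^*\ge\beta_{k-j}$ for $1\le j\le k$. Since $d_{k-j}\le d_k+\min\{j,k-j\}$, this implies
\begin{align*}
Z_k^*&\ge x_i+vk+(y+d_k^{1/3}-3-i),\\
Z_j^*&\ge x_i+vj-(1+i)-\min\{j,k-j\}^{1/3}\qquad(1\le j<k).
\end{align*}
Apply Lemma~\ref{barrier}$(i)$ and sum over $i$. The probability of (\ref{cross}) is at most $C(y+d_k)^3\exp(-k-y-d_k^{1/3})$. The sum over $z$ and $k$ is at most
$$C\sum_{d\ge1}(y+d)^7\exp(-y-d^{1/3}),$$
which tends to 0 as $y\to\infty$. \Cox

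\pf{Proof of Lemma~\ref{euler}}
We use the identities that relate loop erasure, loop soups and random currents \cite[Ch.~9]{LL}, \cite{LW}. Regard the entries $p_{ij}=p_{ji}$ of the restriction $p_J$ as formal variables. Consider walks in $J$ whose loop erasure is the nearest neighbor path from $\min J$ to $\max J$. Such a walk decomposes uniquely into that path and, for each $i$, a closed walk from $i$ in $J\cap[i,\infty)$. By Cramer's rule, the product of the generating functions of these closed walks telescopes. The total weight of such walks is thus $\det(I-p_J)^{-1}\prod_ip_{i,i+1}$.

For independent standard normal variables $\xi_i$,
$$\det(I-p_J)^{-1/2}=\E\exp\Big(\sum_{i<j}p_{ij}\xi_i\xi_j+\tfrac12\sum_ip_{ii}\xi_i^2\Big).$$
This series has nonnegative coefficients and constant term 1, so its square dominates it term by term. Let the degrees of $G$ be $2k_i$, with loops counted twice. Extracting the term belonging to $G$, we see that ${\cal C}(G)$ has probability at least
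$$p(0,1)^{M-1}\,\chi\prod_i(2k_i-1)!!\,,\qquad\chi=\prod_{i<j}\frac{p_{ij}^{G_{ij}}}{G_{ij}!}\prod_i\frac{(p_{ii}/2)^{G_{ii}}}{G_{ii}!}.$$
On the other hand, under $\Pi$ the multiplicities are independent Poisson variables with means $2wp_{ij}$ for $i<j$ and $wp_{ii}$ for loops. Hence
$$\Pi(G)=\exp\Big(w\sum_{i\in J,\,j\notin J}p(i,j)\Big)\,\chi\prod_ie^{-w}(2w)^{k_i}.$$
Finally, $e^{-w}(2w)^k\le(2k/e)^k\le(2k-1)!!$. The first inequality comes from maximizing over $w$, and the second from $\int_{l-1}^l\log(2x)\,dx\le\log(2l-1)$. \Cox

\section{Proof of the bounds for partial covering}

An efficient way of covering a little can be repeated, with random shifts, to cover a lot. Both halves of Theorem~\ref{th2} follow from this observation. Let $\Xi(\lambda,t)$ be the length of the part of $[0,\lambda]$ covered by time $t$, and put
$$p_z(s,t)=\P_z[\Xi(1,t)\ge1-e^{-s}].$$

\begin{lem}\label{repeat}
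Fix $z\in\C$ and $\dd\in(0,1/10)$. There is a constant $c=c(z,\dd)>0$ with the following property. Let $\lambda\ge1$ be an integer, let $s_i,t_i>0$ for $1\le i\le N$, and put $S=\sum s_i$ and $\tau=(\lambda+1)\sum(t_i+\dd)$. Then for $|z'|\le1$ and $\ee<1$,
$$\P_{z'}\big[\Xi(\lambda,\tau)\ge\lambda(1-e^{-(1-2\dd)S})\big]\ge c\prod_{i=1}^N\big(ce^{-s_i}p_z(s_i,t_i)\big)^{\lambda+1}.$$
\end{lem}

\begin{lem}\label{base}
There is a constant $c$ such that for every fixed $u_0>0$,
$$\liminf_{\ee\to0}p_{1/2}(\pi u_0/L,1)\ge c\,\P[|Y_1|>u_0+1].$$
\end{lem}

\pf{Proof of Theorem~\ref{th2}}
After a similarity, the segment is $[0,1]$, the starting point is some fixed $z$, and the time is $t=a^{-2}$. This changes $L$ by an additive constant. Put $u=sL/\pi$. It suffices to prove that
\begin{equation}\label{partial}
-\log p_z(s,t)=(1+o(1))\,\frac{u^2}{2t}\qquad(u\to\infty,\ s\le L).
\end{equation}
Indeed, when $1-\theta<\ee$ the upper bound on the probability follows by monotonicity. The lower bound follows by halving $\ee$: if length at most $\ee/2$ is uncovered at radius $\ee/2$, then everything is covered at radius $\ee$.

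We prove the lower bound on $p_z(s,t)$ for all $s\le2L$, uniformly for $t$ in compact subsets of $(0,\infty)$. Fix $\dd$. By Lemma~\ref{base}, we may fix $u_0$ so large that each factor $ce^{-s_i}p_{1/2}(s_i,1)$ in Lemma~\ref{repeat}, with $s_i=\pi u_0/|\log\ee|$, exceeds $e^{-(1+\dd)u_0^2/2}$ for all small $\ee$.

Dilate space by $\lambda=\lceil u/((1-5\dd)tu_0)\rceil$, so that the radius becomes $\lambda\ee$ and the available time becomes $\lambda^2t$. With probability at least $c\lambda^{-2}$, the path is in the unit disk at time $\dd\lambda^2t$. From there, apply Lemma~\ref{repeat} with $1/2$ in place of $z$ and with
$$t_i=1,\qquad s_i=\frac{\pi u_0}{|\log\lambda\ee|},\qquad N=\Big\lfloor\frac{(1-\dd)\lambda^2t}{(1+\dd)(\lambda+1)}\Big\rfloor .$$
For large $u$ we have $(1-2\dd)N\ge(1-5\dd)\lambda t$, and so $(1-2\dd)S\ge s$. Therefore
$$p_z(s,t)\ge c\lambda^{-2}\exp\big(-(1+\dd)\lambda^2tu_0^2/2\big)\ge\exp\big(-(1+C\dd)u^2/2t\big).$$

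For the upper bound, let $m=u/t$ and $\lambda=\lceil1/\dd\rceil$. Constants $C$ may now depend on $t$, but not on $\dd$. Apply Lemma~\ref{repeat} with $z'=0$, $t_i=ts_i/s$, and the following choice of the $s_i$:
\begin{itemize}
\item if $s\le\sqrt\dd L$, take $N=\lceil(1+3\dd)L/s\rceil$ and all $s_i=s$;
\item if $s>\sqrt\dd L$, take $N=2$, $s_1=s$ and $s_2=(1+3\dd)L-s$.
\end{itemize}
In both cases $(1+3\dd)L\le S\le2L$ and $\tau\le(\lambda+1)(1+C\dd)SL/(\pi m)$. The event in the lemma leaves length at most $\ee$ uncovered. It therefore implies that $[0,\lambda]$ is covered at radius $2\ee$ by time $\tau$. By (\ref{upper}), its probability is at most
$$\exp\big(m^2\tau/2-(1-o(1))\lambda mL^2/\pi\big).$$
The factors $ce^{-s_i}$ are negligible, since $s_i+1=o(ms_iL)$. Comparing the two bounds gives
$$-\sum_i\log p_z(s_i,t_i)\ge\frac{mL}{2\pi}\,(2L-S-C\dd L).$$

In the first case, divide by $N=S/s$ and use $S\le(1+3\dd+\sqrt\dd)L$. In the second case $t_2/t\in[3\dd,2/\sqrt\dd]$, so the lower bound already proved gives $-\log p_z(s_2,t_2)\le(1+o(1))ms_2L/2\pi$, which we subtract. In either case,
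$$-\log p_z(s,t)\ge(1-C\sqrt\dd)\frac{msL}{2\pi}=(1-C\sqrt\dd)\frac{u^2}{2t}.$$
Letting $\dd\to0$ proves (\ref{partial}). \Cox

\pf{Proof of Lemma~\ref{repeat}}
We make $N$ passes along $[0,\lambda]$, in alternating directions, using auxiliary randomness. For pass $i$, let $\theta_i=1-e^{-s_i}$ and $\eta=\dd e^{-s_i}$. Divide the line into cells of length $1+\eta$, with a uniform random shift. At most $\lambda+1$ cells meet $(0,\lambda)$, and we treat them in order.

For a cell with left endpoint $x_0$, wait for time $\dd/2$ and then run until the horizontal line through $z$ is hit. The cell is at bounded distance from where we began. So, on the event that this takes total time at most $\dd$, the hitting point has density at least $c$ on $z+[x_0,x_0+\eta]$. By rejection sampling, there is an event of probability exactly $c\eta$ on which the hitting point is $z+x$, with $x$ uniform on $[x_0,x_0+\eta]$ and independent of the earlier history.

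Next require that length $\theta_i$ of $[x,x+1]$ be covered by the path during the following time $t_i$. This has probability $p_z(s_i,t_i)$. Stop as soon as it happens, and paint the leftmost part, of length exactly $\theta_i$, of the set so covered. If the pass has fewer than $\lambda+1$ cells, toss coins in place of the missing ones. The pass then succeeds with probability exactly $(c\eta\,p_z(s_i,t_i))^{\lambda+1}$, whatever its shift and the earlier history.

Condition on the success of all passes. The shifts remain independent and uniform, and the painted patterns within the cells are independent of each other and of the shifts. So each point of $[0,\lambda]$ escapes paint in pass $i$, independently over $i$, with probability
$$1-\frac{\theta_i}{1+\eta}\le e^{-s_i}(1+\dd\theta_i)\le e^{-(1-\dd)s_i}.$$
The unpainted fraction $U$ therefore has mean at most $e^{-(1-\dd)S}$. If $S\ge1$, Markov's inequality gives $U\le e^{-(1-2\dd)S}$ with probability at least $1-e^{-\dd}$. If $S\le1$, then $1-U\le2S$ always, while its mean exceeds $1-e^{-(1-2\dd)S}$ by at least $\dd S/e$. The same event then has probability at least $\dd/(2e)$. \Cox

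\section{Appendix: proofs of routine lemmas}

\pf{Proof of Lemma~\ref{barrier}}
$(i)$ Write $Z$ as the modulus of a planar Brownian motion. If $Z$ reaches a level during $[k-1,k]$, it ends above that level with conditional probability at least $1/2$. So we may replace $Z_k^*$ by $Z_k$. The density of $Z_k$ at $\rho=x+vk+y'$ is
$$\frac\rho k\,e^{-(x^2+\rho^2)/2k}I_0\Big(\frac{x\rho}k\Big)\le\frac{C\rho/k}{\sqrt{1+x\rho/k}}\,e^{-(\rho-x)^2/2k}\le C(1+|y'|)e^{-v^2k/2-vy'}.$$
Moreover $e^{-v^2k/2}\le e^{-k}n^{k/n}\le Cke^{-k}$. Put $Q=q+|y'|$. We show that, given the planar endpoint, the conditions for $j<k$ hold with probability at most $CQ^2/k$. Integration over $y'\ge y$ then proves $(i)$. We may assume $k\ge6$ and $|y'|\le k/2$, so that $\rho\ge k/2$.

Let the endpoint be $\rho{\bf e}$, where ${\bf e}$ is a unit vector. The path is the linear interpolation plus a planar bridge $w$, so
$$Z_t\le(1-t/k)x+|t\rho{\bf e}/k+w_t|\le x+vt+|y'|+w_t\cdot{\bf e}+|w_t|^2/t.$$
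Put $\xi_j={\rm diam}\,w[j-1,j]+\max_{[j-1,j]}|w_t|^2/t$ and $l=\lfloor k/3\rfloor$. The conditions imply
\begin{equation}\label{deco}
w_t\cdot{\bf e}\ge-Q-j^{1/3}-\xi_j\qquad(t\in[j-1,j],\ 2\le j\le l),
\end{equation}
and the same for the time reversal of $w$. On $[0,l]$, these two paths have joint density at most 3 with respect to two independent Brownian motions. It remains to bound the probability of (\ref{deco}) for a Brownian motion by $CQ/\sqrt l$.

By the integral test of \cite{Uc}, a linear Brownian motion stays above $-1-2t^{1/3}$ up to time $l$ with probability at most $C/\sqrt l$. By scaling, the bound for $-a-2t^{1/3}$ is $Ca/\sqrt l$ when $a\ge1$. Let $j$ be the last index in $[2,l]$ with $\xi_j>j^{1/3}$, or $j=1$ if there is none. After time $j$, (\ref{deco}) keeps $w_t\cdot{\bf e}$ above $-Q-2(t+1)^{1/3}$. Given the path up to time $j$, this has probability at most $C(Q+j+|w_j|)/\sqrt{l-j+1}$. Since $\P[\xi_j>j^{1/3}]\le C\exp(-cj^{1/3})$, Cauchy--Schwarz and a sum over $j$ give $CQ/\sqrt l$.

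$(ii)$ With probability at least $c$, $W_1\in[1,2]$. On positive paths, the law of $Z$ on $[1,n]$ has density
$$(Z_n/Z_1)^{1/2}\exp\Big(\frac18\int_1^nZ_t^{-2}dt\Big)$$
with respect to Brownian motion. This is at least $c\sqrt n$ when $W_n\in[1,2]$. For Brownian motion, the event $W_n\in[1,2]$ has probability at least $cn^{-1/2}e^{-v^2n/2}\ge c\sqrt n\,e^{-n}$. Given the endpoints, $W$ is a bridge from 1 to 1 plus a linear function with values in $[0,1]$. The bridge is positive with probability $1-e^{-2/(n-1)}\ge1/n$, and it is then a Bessel bridge of dimension 3.

The first two thirds of this Bessel bridge, read from either end, have bounded density with respect to a Bessel process $Z'$ of dimension 3 started at 1. Almost surely $\inf_jZ'_j/(1+j)^{1/3}>0$ \cite{DE} and $\sup_{j\ge1}|Z'_j-Z'_{j-1}|/j^{1/4}<\infty$. So for small $c_1$ and large $C_1$, (\ref{late}) has conditional probability at least $1/2$. The product of these factors is at least $ce^{-n}$. \Cox

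\pf{Proof of Lemma~\ref{pot}}
Let $G(x)=K_0(m|x|)/\pi$. Lebesgue measure on the axis has potential $e^{-m|{\rm Im}\,x|}/m$, which is $1/m+O(r)$ in the strip. Write $\nu=\sum\nu_l$ with
$$\nu_l=(x_{l+1}-x_l)(\omega_l+\omega_{l+1})/2.$$
This has the same mass and barycenter as Lebesgue measure $\lambda_l$ on $[x_l,x_{l+1}]$. Since $|\nabla^2G(x)|\le C/|x|^2$, the potentials of $\nu_l$ and $\lambda_l$ at $x$ differ by at most $Cr^3/|x-x_l|^2$ when $|x-x_l|\ge4r$. These errors sum to $O(r)$.

For the boundedly many remaining $l$, use $G(y)={\rm const}+\pi^{-1}\log(r/|y|)+O(1)$ for $|y|\le6r$. The constant cancels, and the logarithmic term of $\lambda_l$ is $O(r)$. For each circle involved, $\int\log(r/|x-y|)\,d\omega_l(y)$ is at least $-C$. It is at most $C$ if $l\ne i$, since $x$ is then at distance at least $r/4$ from the circle. It is at most $Cj_i$ if $l=i$, since $\omega_i\le2\omega_{ij_i0}$. This proves the two inequalities.

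The gradient of $h$ is bounded in the strip, as $h$ is a single layer potential with smooth densities on circles of finitely many kinds. Outside the strip, $|\nabla h|\le C(m+1/r)h$, by the same bound for $G$. \Cox

\pf{Proof of Lemma~\ref{pieces}}
The diffusion is reversible with respect to the measure $\varrho$ of density $\exp(-2\mu(|{\rm Im}\,x|-5)^+)$, which equals area on $\Sigma$. The marking rule is invariant under reversal of a step. From any point of $H_j$, the next step is marked with probability $\dd_0|H_0|$. A piece of type $(i,j)$ is thus a reversible run of unmarked steps from $H_i$ to $H_j$, followed by one marked step. That step avoids $|{\rm Im}\,x|\le3$ and adds $\mu^2/2$ to $V$. This gives the symmetry in $(i)$. A step from $H_0$ to $H_1$ inside $\Sigma$, followed by a marked step, shows that $p(0,1)\ge c$.

From any time at which $B\in\Sigma$, the next three units of time contain a marked step with conditional probability at least $c$. If they do not, wait for the next visit to $\Sigma$ and try again. The wait has mean at most $C/\mu$, and $A^\nu$ does not grow during it. This proves $(iv)$. It also shows that $A_\zeta^\nu-A_\sigma^\nu$ has conditional mean at most $C\gamma(\nu)$ at every stopping time $\sigma\le\zeta$. Now $(iii)$ follows by induction on $l$ from
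$$(A_\zeta-A_\sigma)^l=l\int_\sigma^\zeta(A_\zeta-A_t)^{l-1}dA_t .$$

For $(ii)$, let $S$ be the kernel of an unmarked step. It is symmetric with respect to $\varrho$, and it satisfies $1-S1=\dd_0|H_0|\sum_i\one_{H_i}$ and $S^k1\downarrow0$. With $\kappa=\dd_0|H_0|^2$, every $f\ge0$ therefore satisfies
$$\kappa\sum_i\Q^i\Big[\sum_{0\le k<\zeta}f(B_k)\Big]=\sum_{k\ge0}\int(1-S1)\,S^kf\,d\varrho=\int f\,d\varrho .$$
Take $f(x)=\Q_x[A_1^\nu]$, whose integral is $\nu(\C)$ by the invariance of $\varrho$. \Cox

\pf{Proof of Lemma~\ref{base}}
The local time of $Y$ at 0 up to time 1 has the law of $|Y_1|$. Independently, with probability $c$, $X$ stays in $(1/4,3/4)$ up to time 1. The process $X$ sampled at inverse local time is a standard Cauchy process. Let $S_a$ be the length of the $\ee$-neighborhood of the range of this process up to time $a$. It suffices to show that $\P[S_{u_0+1}\ge\pi u_0/L]\to1$.

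The Green function up to time $a$ is $g_a(x)=(2\pi)^{-1}\log(1+a^2/x^2)$, and its integral is $a$. Let $\bar g_a(x)$ be its average over $[x-\ee,x+\ee]$. Let $f_\ee(x)$ be the probability of hitting this interval from 0 by time $a$. For fixed $a$, the strong Markov property gives, uniformly in $x$,
$$(1-o(1))\,\bar g_a(x)\le Lf_\ee(x)/\pi\le(1+o(1))\,\bar g_{2a}(x).$$
Hence $\E S_a\ge(1-o(1))\pi a/L$ and $\int f_\ee^2=O(L^{-2})$. Considering the order in which two intervals are hit, we also get $\E S_a^2\le2\int f_\ee\int f_{2\ee}\le Ca^2/L^2$ for small $\ee$.

Divide $[0,u_0+1]$ into $N$ intervals of length $a$. The corresponding $N$ neighborhoods have independent lengths. By Chebyshev's inequality, their sum exceeds $\pi(u_0+\frac12)/L$ except with probability $C(u_0+1)^2/N+o(1)$. Viewing the earlier of two parts backward from its end shows that their neighborhoods overlap in mean length at most $\int f_\ee^2=o(1/L)$. Let $\ee\to0$ and then $N\to\infty$. \Cox

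\end{document}
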